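\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}

\begin{document}

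\title{Depth-zero Fargues--Scholze parameters on Frobenius via stable characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a finite extension of $\Q_p$ and let $G$ be a connected reductive $E$-group that splits over an unramified extension. We compute the Fargues--Scholze parameter of every irreducible depth-zero representation of $G(E)$, on Frobenius as well as on inertia, with no condition on $p$. Modulo the center of the centralizer of inertia, it is given by Jordan decomposition followed by Lusztig's classification of unipotent representations. The remaining central twist is determined by the stability of characters. In particular, the Fargues--Scholze parameter of a unipotent representation of a simply connected group is the semisimplification of Lusztig's parameter.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

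Fargues and Scholze \cite{FS} attach a semisimple $L$-parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of a $p$-adic reductive group. For $\pi$ of depth zero, Fu \cite{Fu2} found the restriction of $\varphi_\pi$ to inertia, subject to two geometric assumptions. Cotner and Feng \cite{Co,CF} reached the inertial parameter without those assumptions, and they obtain the whole parameter when $\pi$ is a non-singular supercuspidal representation of depth zero. For singular supercuspidal representations these works leave the image of Frobenius open. In the unipotent case, for example, inertia acts trivially and Frobenius carries all the information. The goal of this paper is to compute Frobenius.

Let $E$ be a finite extension of $\Q_p$ with residue field of order $q$. Let $G$ be a connected reductive $E$-group that splits over an unramified extension. It need not be quasi-split, and $p$ and $q$ are arbitrary. Coefficients are in $\overline\Q_\ell\cong\C$. We take the center of $G$ to be an induced torus. This costs nothing (Subsection \ref{ss:notation}), and Theorems \ref{thm:main}(1), \ref{thm:unip} and \ref{thm:ds} hold verbatim without it.

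Let $\pi$ be an irreducible depth-zero representation of $G(E)$. Deligne--Lusztig theory attaches to $\pi$ a semisimple class $s=\LS(\pi)$ in $\widehat G$. There is a simply connected $E$-group $H$ whose dual group $\widehat H$ is the adjoint group of $Z_{\widehat G}(s)$, and Jordan decomposition attaches to $\pi$ a unipotent representation $\pi_u$ of $H(E)$ (Subsection \ref{ss:jordan}). Write $\lambda(\pi_u)$ for the semisimplification of Lusztig's parameter of $\pi_u$.

On the Galois side, let $\tau_E$ be a topological generator of tame inertia. If $\varphi$ is a tame parameter with $\varphi(\tau_E)=s$, then $\varphi(\Fr)$ normalizes $Z_{\widehat G}(s)$ and so acts on $\widehat H$. This action is an unramified parameter $\overline\varphi$ for $H$.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible depth-zero representation of $G(E)$.
\begin{enumerate}
\item The parameter $\varphi_\pi$ is tame, and $\varphi_\pi(\tau_E)$ is conjugate to $\LS(\pi)$.
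\item We have $\overline\varphi_\pi=\lambda(\pi_u)$.
\end{enumerate}
\end{theorem}

Part (2) is the new assertion. Part (1) comes out of the same proof. It yields the main theorem of \cite{Fu2} for $p$-adic fields, unconditionally and for every $\ell\neq p$ (Corollary \ref{cor:modl}). The case $s=1$ reads as follows.

\begin{theorem}\label{thm:unip}
Let $\pi$ be an irreducible unipotent representation of $G(E)$. Then $\varphi_\pi$ is unramified and equals $\lambda(\pi)$ up to a twist by a weakly unramified character of $G(E)$. If $G$ is semisimple and simply connected, then $\varphi_\pi=\lambda(\pi)$.
\end{theorem}

Lusztig's parametrization is itself canonical only up to such twists. We also obtain two expected properties of the correspondence.

\begin{theorem}\label{thm:ds}
\begin{enumerate}
\item If $\pi$ is a depth-zero discrete series representation of $G(E)$, then $\varphi_\pi$ is the semisimplification of a discrete $L$-parameter.
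\item Let $\sigma$ be a depth-zero discrete series representation of a Levi subgroup $M$ of $G$. As a function of the unramified character $\chi$ of $M(E)$, Harish-Chandra's $\mu(\sigma\chi)$ is a constant multiple of the ratio of $L$-factors $\mu(\varphi_\sigma\chi)$ defined in \eqref{eq:mugal}.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} determines $\varphi_\pi(\Fr)$ up to the center of $Z_{\widehat G}(s)$. The next result removes this ambiguity. Let $[\pi]$ be the elliptic character of $\pi$, and let $\Av$ denote averaging over stable conjugacy classes in all inner twists (Subsection \ref{ss:elliptic}).

\begin{theorem}\label{thm:unique}
On depth-zero representations of the groups considered here, $\pi\mapsto\varphi_\pi$ is the only family of maps to semisimple parameters with the following properties.
\begin{enumerate}
\item It gives the DeBacker--Reeder parameter on regular supercuspidal representations.
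\item It is compatible with parabolic induction and with unramified twists.
\item It takes the same value on $\pi$ and $\pi'$ whenever $\langle\Av[\pi],[\pi']\rangle\ne0$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:unique} characterizes the central twist, but we do not give a closed formula for it. We also do not treat ramified groups or fields of positive characteristic.

\subsection{Reduction to non-supercuspidal representations}
Compatibility with parabolic induction says nothing about a singular supercuspidal representation $\pi$. Our plan is to show that the Fargues--Scholze fiber of $\pi$ also contains non-supercuspidal discrete series, and then to transport information within the fiber.

By a theorem of Hansen, $\Av$ preserves the fibers. We compute $\Av$ on Deligne--Lusztig functions (Theorem \ref{thm:stable}). We then show that a stable combination of singular supercuspidal characters is orthogonal to all of these functions (Theorem \ref{thm:cusp}). This has a useful consequence. If an invariant of representations defines a stable functional, then its values on the supercuspidal members of a fiber are controlled by its values on the other members.

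\subsection{Plancherel measures and formal degrees}
We apply this to two invariants. The first is the $\mu$-function, which lets us pass from Levi subgroups to the non-supercuspidal representations of $G(E)$. The second is the formal degree, viewed as a rational function with one variable for each simple factor of $H$. It shows that the adjoint $\gamma$-factor of $\varphi_\pi$ is proportional to the formal degree of $\pi$. By a theorem of Feng, Opdam and Solleveld, this property singles out Lusztig's parameter.

\subsection{Organization of the paper}
Section \ref{s:basic} sets up Jordan decomposition and states the results that we quote. Section \ref{s:stable} treats the stability of Deligne--Lusztig functions, and Section \ref{s:cusp} treats stable combinations of supercuspidal characters. Section \ref{s:main} proves Theorem \ref{thm:main}. Section \ref{s:cons} deduces the other theorems.

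\subsection{Related work}
The inertial parameter in equal characteristic was computed by Eteve \cite{Et}. The work closest to ours is \cite{Fu2,Co,CF}, and we use Cotner's theorem on non-singular representations as the base of our induction. For unitary and special orthogonal groups, the Fargues--Scholze correspondence has been compared with the endoscopic classification by global methods; see \cite{DHKZ} and its references. Zhu \cite{Zh} constructs another parametrization of depth-zero representations, and \cite{GHILZ} works towards comparing it with that of \cite{FS}. We use neither. Over function fields, statements like Theorem \ref{thm:ds} are proved globally in \cite{GL,GHS}.

Several of our tools are borrowed. The idea of extracting stability from the character formula of \cite{HKW} is due to Fu \cite{Fu1}, and we use it in the form given by Hansen \cite{Ha}. Under restrictions on $p$, or in equal characteristic, the stability of Deligne--Lusztig functions is studied in \cite{DR,KV,BV}. Base change of large prime degree is used in \cite{Co,CF}; our descent in Subsection \ref{ss:descent} is an elementary form of it. Lemma \ref{lem:planch} follows an argument of Shahidi \cite[\S9]{Sh}. Recognizing unipotent parameters by formal degrees goes back to Reeder \cite{Re}. The identity \eqref{eq:relation} is related to the elliptic fake degrees of Ciubotaru and Opdam \cite{CO}.

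\subsection{Notation}\label{ss:notation}
Every $G$ that splits over an unramified extension embeds in a group $\widetilde G$ of the same kind, with the same derived group and with an induced torus as center. Every irreducible depth-zero $\pi$ occurs in the restriction of an irreducible depth-zero $\widetilde\pi$, and $\varphi_\pi$ is the image of $\varphi_{\widetilde\pi}$ by \cite[Theorem I.9.6]{FS}. So we assume that the center $Z$ of $G$ is an induced torus. Levi subgroups inherit this property. It implies that $G(E)\to G_{\mathrm{ad}}(E)$ is onto and that centralizers of semisimple elements of $\widehat G$ are connected.

\begin{itemize}
\item $k$ is the residue field, $\varpi$ a uniformizer, $\breve E$ the completed maximal unramified extension, $I_E\subset W_E$ the inertia and Weil groups, and $\Fr$ a lift of Frobenius.
\item $G^*$ is the quasi-split form of $G$. We fix one inner twist for each class in $H^1(E,G^*_{\mathrm{ad}})$. The absolute Weyl group is $W$.
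\item $A_G$ is the maximal split central torus, and $\Lambda_G=X_*(A_G)(\varpi)$. Every irreducible representation has an unramified twist that is trivial on $\Lambda_G$.
\item For $y$ in the reduced building, $G_y$ is the parahoric subgroup, $G_y^+$ its pro-unipotent radical, and $\sG_y$ the reductive quotient over $k$.
\item The semisimplification of $\phi:W_E\times\mathrm{SL}_2\to{}^LG$ is $w\mapsto\phi(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2}))$. A semisimple parameter is \emph{of discrete type} if it arises in this way from a discrete $\phi$.
\item $f\sim g$ means that $f$ is a nonzero constant multiple of $g$. The $d$-th cyclotomic polynomial is $\Phi_d$.
\end{itemize}

\section{Basic notions}\label{s:basic}

\subsection{Depth-zero representations and Deligne--Lusztig theory}
A \emph{pair} $(T,\theta)$ consists of an unramified maximal torus $T\subset G$ and a character $\theta$ of $\sT(k)$, where $\sT$ is the reduction of $T$. The building $\cB(T)$ is an affine space and a union of facets. It is a vertex when $T$ is elliptic, and then $T(E)$ is the product of $\Lambda_G$ and its maximal compact subgroup. For $\pi$ of finite length, put
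\[
m_\pi(T,\theta)=(-1)^{\rk_EG-\rk_ET}\,\langle\pi^{G_y^+},R_{\sT}^{\sG_y}\theta\rangle,\qquad y\in\cB(T).
\]
This integer does not depend on $y$. If $\pi$ is irreducible of depth zero, then all pairs with $m_\pi\neq0$ define the same class $s=\LS(\pi)$ in $\widehat G$, and $\LS$ is compatible with parabolic induction \cite{La}.

Let $R_\theta$ be the set of roots whose coroots are orthogonal to $\theta$. It is dual to the root system of $Z_{\widehat G}(s)$, and its Weyl group is the stabilizer of $\theta$ in $W$. We call $\theta$ and $s$ \emph{regular} if $R_\theta=\emptyset$, and \emph{singular} otherwise. Let $R_1,\dots,R_n$ be the unions of the Frobenius orbits of irreducible components of $R_\theta$. Write
\[
X_*(T/A_G)_\Q=V_0\oplus V_1\oplus\dots\oplus V_n,
\]
where $V_i$ is spanned by $R_i^\vee$ for $i\geq1$ and $V_0$ is killed by $R_\theta$. The index set and the action of Frobenius on $V_0$ depend only on $s$. For variables $x=(x_1,\dots,x_n)$, set
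\begin{equation}\label{eq:d}
\Delta_{T,\theta}(x)=\prod_{i\ge1}x_i^{-\dim V_i/2}\det(x_i-\Fr\mid V_i),\qquad
d_\pi(x)=\sum_{(T,\theta)}\frac{m_\pi(T,\theta)}{|W(T,\theta)|\,\Delta_{T,\theta}(x)}.
\end{equation}
The sum runs over $G(E)$-classes of \emph{elliptic} pairs of class $s$, and $W(T,\theta)$ is the stabilizer of $\theta$ in $N_G(T)(E)/T(E)$.

For a representation $\rho$ of $\sG_y(k)$ whose Lusztig series all have class $s$, define $d(\rho)$ by the same formula, now summing over \emph{all} classes of pairs in $\sG_y$. Then $d(\rho)(q,\dots,q)$ is $\dim\rho/|\sG_y(k)|_{p'}$ times a positive constant that depends only on $s$.

\begin{lemma}\label{lem:EP}
With $\cF$ running over the $G(E)$-orbits of facets,
\begin{equation}\label{eq:EP}
d_\pi=\sum_{\cF}\frac{(-1)^{\dim\cF}}{[\operatorname{Stab}(\cF):\Lambda_GG_\cF]}\;d(\pi^{G_\cF^+}).
\end{equation}
In particular, for $\pi$ in the discrete series, $d_\pi(q,\dots,q)$ is a positive multiple of the formal degree.
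\end{lemma}

\begin{proof}
Expand the right side, and lift the tori of $\sG_\cF$ to unramified tori of $G$ as in \cite{DB}. The coefficient of $m_\pi(T,\theta)/\Delta_{T,\theta}$ is the orbifold Euler characteristic of $\cB(T)$ modulo the normalizer of $(T,\theta)$. This is $1/|W(T,\theta)|$ for elliptic $T$. Otherwise the quotient is finitely covered by a compact torus of positive dimension, so the coefficient is $0$. At $x_i=q$ the right side is, up to a positive constant, the value at $1$ of the Euler--Poincar\'e function of \cite[III.4]{SS}.
\end{proof}

\subsection{Jordan decomposition}\label{ss:jordan}
Let $\pi$ be irreducible of depth zero with supercuspidal support $(M,\sigma)$. Then $\sigma$ contains a cuspidal representation $\kappa$ of the reductive quotient $\sM(k)$ of a maximal parahoric subgroup of $M(E)$. Choose a pair $(T,\theta)$ in $M$ such that $\kappa$ occurs in $R_\sT^\sM\theta$. The torus $T$ is elliptic in $M$. Put $\cA=\cB(T)$.

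Consider the affine roots of $(G,T)$ over $\breve E$ with gradient in $R_\theta$, together with the action of Frobenius. They define a simply connected $E$-group $H$ with an unramified maximal torus $T_H$. It is a product of groups with root systems $R_1,\dots,R_n$. For $y\in\cA$, the roots of $\sH_y$ are the roots of $\sG_y$ that lie in $R_\theta$. Let $H_M\subset H$ be the Levi subgroup whose roots are those in $M$. The Jordan decomposition of characters \cite{Lu1,Lu2} attaches to $\kappa$ a cuspidal unipotent representation $\kappa_u$ of $\sH_y(k)$, for $y$ generic in $\cA$. We use the following known facts.

\smallskip
(J1) By Morris \cite{Mo}, the Hecke algebra $\cH(G,\kappa)$ has a basis indexed by a group $W(\kappa)$ acting on $\cA$. It contains the Iwahori--Hecke algebra $\cH_\kappa$ of a normal affine reflection subgroup $W_\kappa$. The reflecting hyperplanes and the parameters are the same for $(G,\kappa)$ and for $(H,\kappa_u)$; see \cite[Theorem 8.6]{Lu1} and \cite{Oh}. As $H$ is simply connected, this gives $\cH_\kappa=\cH(H,\kappa_u)$ \cite[\S1]{Lu3}.

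Restricting the $\cH(G,\kappa)$-module of $\pi$ to $\cH_\kappa$ gives a unipotent representation $J(\pi)$ of $H(E)$ of finite length. We write $\pi_u$ for any irreducible subquotient of $J(\pi)$.

\smallskip
(J2) Let $Q\subset W_\kappa$ be the subgroup of translations. Then $\cH(H_M,\kappa_u)=\C[Q]\subset\cH(M,\kappa)$. By the theory of covers, $\pi_u$ has supercuspidal support $(H_M,\sigma_u)$, where $\sigma_u$ corresponds to a character of $Q$ that occurs in the module of $\sigma$. An unramified character $\chi$ of $M(E)$ induces one of $H_M(E)$, and $(\sigma\chi)_u=\sigma_u\chi$.

\smallskip
(J3) Let $\alpha$ be a reduced root of $A_M$, let $M_\alpha\supset M$ be the associated Levi subgroup, and let $\mu_\alpha$ be its $\mu$-function. If all roots of $R_\theta$ in $M_\alpha$ lie in $M$, then $\mu_\alpha(\sigma\chi)$ is constant. Otherwise the reflections of $W_\kappa$ in the direction $\alpha$ generate an infinite dihedral group, with parameters $q_1\ge q_0>1$. Let $h_\alpha\in Q$ generate its translations, and put $X=(\sigma_u\chi)(h_\alpha)$. By the compatibility of types with Plancherel measures \cite{BHK}, both $\mu_\alpha(\sigma\chi)$ and $\mu_\alpha(\sigma_u\chi)$ are positive multiples of
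\begin{equation}\label{eq:mu0}
\frac{(1-X^2)(1-X^{-2})}{(1-aX)(1-aX^{-1})(1+bX)(1+bX^{-1})},\qquad a=(q_0q_1)^{-1/2},\quad b=(q_0/q_1)^{1/2}.
\end{equation}
The zeros of \eqref{eq:mu0} lie on the unit circle. It has exactly one pole of largest modulus, namely $X=a^{-1}$, and this pole is simple. The elements $h_\alpha$ generate $Q$.

\begin{lemma}\label{lem:dJ}
The function $d_\pi$ is a constant multiple of $d_{J(\pi)}$. If $\pi$ is supercuspidal, then $d_\pi$ is a positive multiple of $d(\kappa_u)$.
\end{lemma}

\begin{proof}
We begin with finite groups. Let $y\in\cA$, and let $\rho$ be an irreducible representation of $\sG_y(k)$ in the Harish-Chandra series of $(\sM,\kappa)$. Its Hecke module restricts to the finite parabolic subalgebra of $\cH_\kappa$ at $y$. This restriction defines a representation $\rho_u$ of $\sH_y(k)$. Let $c_y$ be the index of $W_{\kappa,y}$ in the relative Weyl group of $(\sM,\kappa)$ in $\sG_y$. Let $C=d(\kappa)/d(\kappa_u)$, which is a positive constant by Jordan decomposition. We claim that
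\begin{equation}\label{eq:finite}
d(\rho)=C\,c_y^{-1}\,d(\rho_u).
\end{equation}

Suppose first that $\sG_y$ has connected center. Then $C=c_y=1$, and Jordan decomposition commutes with Harish-Chandra induction and restriction \cite[\S4.7]{GM}. The Jordan correspondent $\bigotimes_i\rho_i'$ of $\rho$ satisfies $d(\rho)=\prod_id(\rho'_i)(x_i)$. Likewise $\rho_u=\bigotimes_i\rho_{u,i}$.

Fix $i$. Let $\mathsf L\supset\sM$ be a Levi subgroup of $\sG_y$ that contains all roots of $\sG_y$ in $R_i$, and that meets each other $R_j$ only in roots of $\sM$. Restriction to $\mathsf L$ isolates $\rho_i'$ on the one hand, and the $i$-th tensor factor of the Hecke module on the other. In a Harish-Chandra series, the generic degree divided by the prime-to-$p$ order polynomial is the same quantity for the cuspidal pair, divided by the Schur element of the Hecke module \cite[Theorem 3.2.18]{GM}. Applying this in $\mathsf L$ and in $\sH_y$ gives $d(\rho_i')=d(\rho_{u,i})$, which proves \eqref{eq:finite}.

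In general, choose a regular embedding of $\sG_y$. The constituents of $\rho_u$ correspond to irreducible representations of the larger group whose restrictions contain $\rho$. All of these have $d$ proportional to $d(\rho)$. So the two sides of \eqref{eq:finite} are proportional. They agree at $x_i=q$ by Clifford theory for Schur elements.

We return to $G$. If Frobenius fixes a nonzero vector of $V_0$, then no pair of class $s$ is elliptic and $d_\pi=0$. Otherwise $\cA=\cB(T_H)$, and $W_\kappa$ has finite index $N$ in $W(\kappa)/\Lambda_G$. Split each $\pi^{G_\cF^+}$ in \eqref{eq:EP} into Harish-Chandra series. Each series is $G(E)$-conjugate to that of $(\sM,\kappa)$ at a facet of $\cA$, and this facet is unique up to $W(\kappa)$ \cite{Mo}. By \eqref{eq:finite},
\[
d_\pi=\frac CN\sum_{\cF\subset\cA\ \mathrm{mod}\ W_\kappa}(-1)^{\dim\cF}\,d\big(J(\pi)_\cF\big),
\]
where $J(\pi)_\cF$ is the part of $J(\pi)^{H_\cF^+}$ in the series of $\kappa_u$. The sum does not change when the facets of $G$ are merged into those of $H$. It then becomes \eqref{eq:EP} for $J(\pi)$. For supercuspidal $\pi$, the space $\cA$ is a point.
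\end{proof}

\subsection{Unipotent representations}
For a semisimple parameter $\varphi$ of a Levi subgroup $M\subset G$, let $U=(\widehat{\mathfrak g}/\widehat{\mathfrak m})^{\varphi(I_E)}$ and
\begin{equation}\label{eq:mugal}
\mu(\varphi)=\frac{\det(1-\varphi(\Fr)\mid U)}{\det(1-q^{-1}\varphi(\Fr)\mid U)}.
\end{equation}
We regard $\mu(\varphi\chi)$ as a rational function of $\chi$. It is the product of the analogous factors $\mu_\alpha$ for the groups $M_\alpha$.

Next let $\lambda$ be an unramified parameter of discrete type, and let $\widehat{\mathfrak h}_i$ be the Frobenius-simple factors of the derived Lie algebra of the dual group. Write the eigenvalues of $\lambda(\Fr)$ on $\widehat{\mathfrak h}_i$ as $\zeta q^e$ with $|\zeta|=1$. Put
\[
\gamma(\lambda,x)=\prod_ix_i^{-\dim\widehat{\mathfrak h}_i/2}\prod_{(\zeta,e)}\frac{1-\zeta x_i^{e}}{1-\zeta x_i^{e-1}},
\]
omitting every factor of the numerator or denominator that vanishes identically. Up to a constant, this is the adjoint $\gamma$-factor with $q$ replaced by one variable for each simple factor.

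\begin{theorem}[\cite{Lu3,So,Op,FOS1,FOS2}]\label{thm:U}
For groups that split over an unramified extension, the semisimplified Lusztig parameter $\lambda(\pi)$ of a unipotent representation $\pi$ is compatible with products, parabolic induction, unramified twists, and passage to the simply connected cover of the derived group. It has the following properties.
\begin{enumerate}
\item For $\sigma$ supercuspidal on a Levi subgroup, $\mu_\alpha(\sigma\chi)\sim\mu_\alpha(\lambda(\sigma)\chi)$.
\item Let the group be simply connected. Then $d_\pi\in\C\,\gamma(\lambda(\pi),x)$ if $\lambda(\pi)$ is of discrete type, and $d_\pi=0$ otherwise.
\item Let $\pi$ be supercuspidal. Modulo the center of the dual group, $\lambda(\pi)$ is the only unramified parameter of discrete type with $\gamma(\lambda,x)\sim d_\pi$.
\end{enumerate}
\end{theorem}

Part (3) is \cite[Theorem 1]{FOS1}, applied to each simple factor. Parts (1) and (2) are the formulas of Hiraga--Ichino--Ikeda, proved in \cite{Op,FOS2}.

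Let us explain the form in which (2) is stated. The function $d$ vanishes on parabolically induced representations, so the Langlands classification reduces (2) to tempered $\pi$. The Hecke module of a tempered $\pi$ deforms with $q$. Along the deformation, its restrictions to finite parabolic subalgebras are constant, it stays discrete or stays non-discrete, and the constant in the formal degree formula does not change \cite{OS}. By Lemma \ref{lem:EP}, $d_\pi(x)$ is the formal degree of the deformed module, or $0$ if that module is not discrete.

\subsection{Elliptic characters and the Fargues--Scholze correspondence}\label{ss:elliptic}
Recall from \cite[Theorem I.9.6]{FS} that $\pi\mapsto\varphi_\pi$ is compatible with parabolic induction and with twisting by characters. For regular representations we need two further results.

\begin{theorem}\label{thm:regular}
Let $\sigma$ be a regular depth-zero supercuspidal representation of a Levi subgroup $M$ of $G$, where $M=G$ is allowed.
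\begin{enumerate}
\item \textup{(Cotner \cite[Theorem 1.1.1]{Co})} The parameter $\varphi_\sigma$ is the one constructed by DeBacker--Reeder and Kaletha. In particular it is tame, and $\varphi_\sigma(\tau_E)$ is conjugate to $\LS(\sigma)$.
\item \textup{(Solleveld--Xu \cite[Theorem 1(e),(f)]{SX})} If the representation of $G(E)$ induced from $\sigma$ has an essentially square-integrable subquotient, then that parameter is of discrete type for $G$.
\end{enumerate}
\end{theorem}

Let $\cE$ be the space of functions on the strongly regular elliptic classes of all inner twists of $G^*$ that is spanned by the functions
\[
[\pi]=(-1)^{\rk_EG_{\mathrm{ad}}}\,\Theta_\pi.
\]
Here $G$ runs over the inner twists, $\pi$ runs over the irreducible representations of $G(E)/\Lambda_G$, and $\Theta_\pi$ is the character. We give $\cE$ the elliptic inner product. Supercuspidal characters are orthonormal, and characters with different supercuspidal supports are orthogonal \cite{SS}. So $\cE$ is the orthogonal sum of the subspaces $\cE_\varphi$ spanned by the Fargues--Scholze fibers. Let $e_\varphi$ be the projection onto $\cE_\varphi$.

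For an elliptic maximal torus $T\subset G^*$, let $\cX_T$ be the set of admissible embeddings of $T$ into the inner twists $G$, up to $G(E)$-conjugacy. It is identified with $H^1(E,T/Z)$. The stable class of a strongly regular $\gamma\in T(E)$ consists of the classes $j(\gamma)$ for $j\in\cX_T$. Averaging over stable classes is an orthogonal projection, which we call $\Av$.

By \cite[\S6]{Ar} (see also \cite[Chapter XI]{MW}), $\Av$ preserves $\cE$. Its image consists of the stable elliptic tempered virtual characters of $G^*(E)$, each taken together with its transfers to the inner twists.

\begin{theorem}[Hansen {\cite[Theorems 1.1 and 1.4]{Ha}}]\label{thm:hansen}
The action of the spectral Bernstein center preserves stable tempered virtual characters, and it commutes with their transfer to extended pure inner forms. Consequently $\Av$ commutes with every $e_\varphi$.
\end{theorem}

For the consequence, note that all our inner twists are extended pure inner forms, because $Z$ is connected. The spectral center acts on $\cE_\varphi$ through evaluation at $\varphi$, and it separates parameters. So the self-adjoint operator $e_\varphi$ preserves the image of $\Av$.

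\section{Stability of Deligne--Lusztig functions}\label{s:stable}

\subsection{The statement}
Let $T\subset G^*$ be an elliptic unramified maximal torus and $\theta$ a character of $\sT(k)$. Let $j\in\cX_T$ be an embedding into $G$, and let $y$ be the vertex of $jT$. Inflate $R_{\sT}^{\sG_y}\theta$ to $\Lambda_GG_y$ and extend it by zero to a function $\dot R$ on $G(E)$. For $\gamma$ strongly regular elliptic in $G(E)$, define the finite sum
\[
\Psi_{j,\theta}(\gamma)=\sum_{g\in G(E)/\Lambda_GG_y}\dot R(g^{-1}\gamma g).
\]
Set $\Psi_{j,\theta}=0$ on the other inner twists. Since $T$ is elliptic, $\dot R$ has trace zero on all properly induced representations. Hence $\Psi_{j,\theta}\in\cE$, and the Weyl integration formula gives
\begin{equation}\label{eq:pairing}
\langle\Psi_{j,\theta},[\pi]\rangle=m_\pi(jT,\theta).
\end{equation}

\begin{theorem}\label{thm:stable}
For all $T$, $\theta$ and $j$, we have
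$\Av\,\Psi_{j,\theta}=|\cX_T|^{-1}\sum_{j'\in\cX_T}\Psi_{j',\theta}$.
\end{theorem}

Fix $T$ and $j$, and let $D(\theta)$ be the difference of the two sides.

\subsection{The proof for large residue fields}
Let $r=\dim T$. In this subsection, implied constants depend only on the root datum, and $q$ is large in terms of the root datum. We use the following form of the uncertainty principle twice: a nonzero linear combination of at most $N$ characters of a finite abelian group is nonzero on at least $1/N$ of the group.

\emph{Step 1.} Let $t\in\sT(k)$ have trivial stabilizer in $W$. This holds for all but $O(q^{r-1})$ elements. The sum $\sum_\theta\theta(t)^{-1}R_\sT^{\sG_y}\theta$ is $|\sT(k)|$ times the characteristic function of the class of $t$ \cite[\S7]{DL}.

Let $C_t\subset T(E)$ be the product of $\Lambda_G$ and the preimage of $t$. By Hensel's lemma, every element of $G_y$ that reduces to the class of $t$ is $G_y$-conjugate into $j(C_t)$. An element that conjugates one member of $j(C_t)$ to another fixes the Teichm\"uller lift of $t$, so it lies in $jT(E)$. Therefore $\sum_\theta\theta(t)^{-1}\Psi_{j,\theta}$ is $|\sT(k)|$ times the characteristic function of the classes that meet $j(C_t)$.

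For $\gamma\in C_t$, the class of $j'(\gamma)$ meets $j(C_t)$ only when $j'=j$. It follows that
\begin{equation}\label{eq:vr}
\sum_\theta\theta(t)^{-1}D(\theta)=0 .
\end{equation}

\emph{Step 2.} Two supercuspidal representations that contain the same depth-zero type differ by a weakly unramified twist. So the restriction $\varphi_\pi|_{I_E}$ is the same for all irreducible $\pi$ that contain a given irreducible representation of $\sG_y(k)$.

A Deligne--Lusztig character has at most $|W|$ constituents, and there are $O(q^{r-1})$ singular characters $\theta'$. By \eqref{eq:pairing}, the functions $\Psi_{j',\theta'}$ with $\theta'$ singular and $j'\in\cX_T$ involve only $O(q^{r-1})$ inertial parameters. Call $\theta$ \emph{good} if it is regular and the tame inertial parameter of its class is not one of these. All but $O(q^{r-1})$ characters are good.

Let $\theta$ be good, and let $e$ be the sum of the projections $e_\varphi$ over all $\varphi$ with the inertial parameter of $\theta$. By Theorems \ref{thm:regular}(1) and \ref{thm:hansen}, we have $eD(\theta')=D(\theta')$ if $\theta'$ has the same class as $\theta$, and $eD(\theta')=0$ otherwise. Applying $e$ to \eqref{eq:vr} leaves at most $|W|$ terms. The resulting relation holds for all but $O(q^{r-1})$ elements $t$. The uncertainty principle gives $D(\theta)=0$.

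\emph{Step 3.} Fix $\gamma$. By the character formula \cite[Theorem 4.2]{DL}, the function $\theta\mapsto D(\theta)(\gamma)$ is a linear combination of the functions $\theta\mapsto\theta(t')$. Here $t'$ runs over the elements of $\sT(k)$ whose Teichm\"uller lift is geometrically conjugate to the absolutely semisimple part of $\gamma$ modulo $\Lambda_G$. There are at most $|W|$ such elements. The function vanishes on all good $\theta$, so it vanishes identically.

\subsection{Descent to arbitrary residue fields}\label{ss:descent}
Now let $q$ be arbitrary. Fix $\theta$, and fix $\gamma$ with centralizer $T_\gamma$. Let $\ell'$ be a large prime with $\ell'\equiv1\pmod{|\sT(k)|}$. Let $E'/E$ be the unramified extension of degree $\ell'$, with residue field $k'$ and with Galois group generated by $\varsigma$.

The tori $T$ and $T_\gamma$ remain elliptic over $E'$, and $\Lambda_G$ does not change. By Tate--Nakayama duality, base change is bijective on $\cX_T$, on $\cX_{T_\gamma}$ and on $H^1(E,G^*_{\mathrm{ad}})$. Let $\theta'=\theta\circ N_{k'/k}$, and write $\Psi'$ and $\dot R'$ for the objects over $E'$. We claim that
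\begin{equation}\label{eq:cong}
\Psi'_{j,\theta'}(\gamma)\equiv\Psi_{j,\theta}(\gamma)\pmod{\mathfrak l}
\end{equation}
for any prime $\mathfrak l$ above $\ell'$.

The element $\varsigma$ permutes the terms of $\Psi'_{j,\theta'}(\gamma)$ and preserves their values. By Lang's theorem, the fixed terms are indexed by $G(E)/\Lambda_GG_y$. It remains to show that $\dot R'(g)\equiv\dot R(g)$ for $g\in\sG_y(k)$.

Let $Y$ and $Y'$ be the Deligne--Lusztig varieties of $\sG_y$ and of $\operatorname{Res}_{k'/k}\sG_y$, formed with the same Borel subgroup. Then $\varsigma$ acts algebraically on $Y'$ with fixed locus $Y$. Let $t\in\sT(k)$. The Lefschetz number of $(g,t)$ on $Y'$ is congruent modulo $\ell'$ to that of $(g,t)\varsigma$. By \cite[Theorem 3.2]{DL}, the latter equals the Lefschetz number of $(g,t)$ on $Y$.

The value $\dot R'(g)$ is the average over $t\in\sT(k')$ of these Lefschetz numbers, weighted by $\theta'(t)^{\pm1}$. The elements outside $\sT(k)$ contribute in orbits of size $\ell'$. Moreover $|\sT(k')|\equiv|\sT(k)|$, and $\theta'$ restricts to $\theta^{\ell'}=\theta$ on $\sT(k)$. This proves \eqref{eq:cong}.

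The same congruence holds for all $j'\in\cX_T$ and all stable conjugates of $\gamma$. The theorem is known over $E'$. So the algebraic integer $|\cX_T|\,|\cX_{T_\gamma}|\,D(\theta)(\gamma)$ lies in primes above infinitely many $\ell'$, and it must be zero. This proves Theorem \ref{thm:stable}. \qed

\section{Stable combinations of supercuspidal characters}\label{s:cusp}

\subsection{The statement}
\begin{theorem}\label{thm:cusp}
Let $s$ be singular, and let $\Theta$ be a linear combination of supercuspidal characters of $G^*(E)/\Lambda_G$. Suppose that for each elliptic pair $(T,\theta)$ of class $s$, the number $\langle\Theta,\Psi_{j,\theta}\rangle$ is the same for all embeddings $j$ into $G^*$. Then all these numbers are zero.
\end{theorem}

We deduce this from a statement about Weyl groups. Let $R\neq\emptyset$ be a root system with Weyl group $W_R$, coroot lattice $Q^\vee$, coweight lattice $P^\vee$, and a diagram automorphism $\vartheta$.

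Let $\tilde w\in Q^\vee\rtimes W_R\vartheta$ have elliptic linear part $w$. It has a unique fixed point $y$. Let $W_y$ be the stabilizer of $y$ in $Q^\vee\rtimes W_R$, identified with its image in $W_R$. The coset $W_yw$ is the type of a finite reductive group. Call a function on this coset \emph{cuspidal} if it is a linear combination of the functions $v\mapsto\langle\kappa,R_v(1)\rangle$, where $\kappa$ is cuspidal unipotent.

\begin{proposition}\label{prop:weyl}
Let $f$ be a class function on $W_R\vartheta$ whose restriction to each such coset $W_yw$ is cuspidal. Then $f=0$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:weyl}}
By fixing the coordinates in all factors but one, we may assume that $\vartheta$ permutes the components of $R$ transitively. By passing to a power of $\vartheta$, we may assume that $R$ is irreducible. Let $r$ be its rank.

Taking $y=0$, we see that $f$ itself is cuspidal, and so is supported on elliptic elements. For a cuspidal unipotent character $\kappa$ of type $(R,\vartheta)$, the degree formula gives
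\begin{equation}\label{eq:hk}
\sum_{w\in W_R\vartheta}\frac{\langle\kappa,R_w(1)\rangle}{\det(x-w)}\sim\frac{x^{a}}{h_\kappa(x)},
\end{equation}
where $h_\kappa$ is a product of cyclotomic polynomials. We read $h_\kappa$ from \cite[\S\S13.7--13.9]{Ca1}. In each type the exponent $a$ is the same for all $\kappa$. Characters with the same $h_\kappa$ are Galois conjugate, so they have the same multiplicities in the $R_w(1)$.

If there is no cuspidal unipotent character, for instance in split type $A$, we are done. Three cases remain.

\smallskip
\emph{Case 1: classical types and $E_7$.} Here $-1\in W_R\vartheta$, and there is a single polynomial $h_\kappa$:
\[
\begin{array}{ll}
{}^2A_r,\ r+1=m(m+1)/2: & (x+1)^{-1}\prod_{i=1}^m(x^{2i-1}+1)^{m+1-i},\\[2pt]
B_r,\,C_r,\ r=m(m+1): & \prod_{i=1}^{2m}(x^i+1)^{2m+1-i},\\[2pt]
D_r,\,{}^2D_r,\ r=m^2: & \prod_{i=1}^{2m-1}(x^i+1)^{2m-i},\\[2pt]
E_7: & \Phi_2^7\Phi_6^3\Phi_{10}\Phi_{14}\Phi_{18}.
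\end{array}
\]
Each vanishes to order $r$ at $x=-1$. On the left of \eqref{eq:hk}, only $w=-1$ can produce a pole of that order. So it suffices to prove that $f(-1)=0$.

Let $\beta$ be a long root, and let $\tilde w$ be the map $z\mapsto\beta^\vee-z$. It fixes $y=\beta^\vee/2$. The roots that are integral at $y$ are $\pm\beta$ and the roots orthogonal to $\beta$. Thus $W_yw$ has a Frobenius-stable factor of type $A_1$. It carries no nonzero cuspidal function, and $f(-1)=0$.

\smallskip
\emph{Case 2: split $E_6$.} There is a single polynomial $h_\kappa=\Phi_3^3\Phi_6^2\Phi_9\Phi_{12}$. So it suffices to show that $f$ vanishes on the unique class with characteristic polynomial $\Phi_3^3$. This class meets the stabilizer of the vertex of type $3A_2$, which carries no nonzero cuspidal function.

\smallskip
\emph{Case 3: ${}^3D_4$, ${}^2E_6$, $G_2$, $F_4$, $E_8$.} In these types $1-\vartheta$ is bijective on $P^\vee/Q^\vee$. Let $w$ be elliptic with $\det(1-w)\neq1$. Choose $\nu\in Q^\vee$ outside $(1-w)Q^\vee$. The fixed point $y=(1-w)^{-1}\nu$ of $z\mapsto\nu+wz$ is not in $Q^\vee$, and hence not in $P^\vee$. So $y$ is not hyperspecial.

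By inspection of the affine Dynkin diagrams, the type of a non-hyperspecial vertex either has a factor of split type $A$ (possibly over a larger field), or is $B_4$, $D_8$ or ${}^2D_5$. None of these has a cuspidal unipotent character. So $f$ is supported on elements with $\det(1-w)=1$. Since $\Phi_d(1)\neq1$ when $d$ is a prime power, the function
\[
g(x)=x^{-a}\sum_w\frac{f(w)}{\det(x-w)}=\sum_i\frac{c_i}{h_i(x)}
\]
has no pole at a root of unity of prime power order. Here the $h_i$ are the distinct polynomials $h_\kappa$.

For ${}^3D_4$ these are $\Phi_2^2\Phi_3^2\Phi_6^2$ and $\Phi_2^2\Phi_6^2\Phi_{12}$. For ${}^2E_6$ they are $\Phi_2^6\Phi_3^2\Phi_4^2\Phi_6^3$ and $\Phi_3^2\Phi_6^3\Phi_{12}\Phi_{18}$. In both types, the absence of poles at $\Phi_2$ and $\Phi_3$ forces both $c_i$ to vanish, so $f=0$.

For the three split types, the polynomials are listed below together with integers $n_i$.
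\[
\begin{array}{c|lr|lr|lr}
i& G_2:\ h_i&n_i&F_4:\ h_i&n_i&E_8:\ h_i&n_i\\ \hline
1&\Phi_2^2\Phi_3&1&\Phi_2^4\Phi_3^2\Phi_4^2&1&\Phi_2^8\Phi_3^4\Phi_4^4\Phi_5^2\Phi_6^4&1\\
2&\Phi_2^2\Phi_6&-3&\Phi_2^4\Phi_6^2\Phi_8&-6&\Phi_2^8\Phi_3^2\Phi_6^4\Phi_8^2\Phi_{10}^2\Phi_{12}&-10\\
2'&&&\Phi_2^4\Phi_4^2\Phi_6^2&3&\Phi_2^8\Phi_4^4\Phi_6^4\Phi_{10}^2\Phi_{12}^2&15\\
3&\Phi_3\Phi_6&2&\Phi_3^2\Phi_6^2\Phi_{12}&8&\Phi_2^2\Phi_3^4\Phi_6^4\Phi_{12}^2\Phi_{15}\Phi_{18}&20\\
4&&&\Phi_4^2\Phi_8\Phi_{12}&-6&\Phi_4^4\Phi_8^2\Phi_{12}^2\Phi_{20}\Phi_{24}&-30\\
5&&&&&\Phi_5^2\Phi_{10}^2\Phi_{15}\Phi_{20}\Phi_{30}&24\\
6&&&&&\Phi_2^2\Phi_3^2\Phi_6^4\Phi_{12}\Phi_{18}\Phi_{24}\Phi_{30}&-20
\end{array}
\]
The $n_i$ are the signed sizes of the conjugacy classes of $S_3$, $S_4$ and $S_5$. In each type, clearing denominators verifies the identity
\begin{equation}\label{eq:relation}
\sum_in_i/h_i=0 .
\end{equation}
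After subtracting a multiple of \eqref{eq:relation}, we may assume that $c_2=0$. We show that all the $c_i$ then vanish.

\begin{itemize}
\item For $G_2$, the pole at $\Phi_2$ gives $c_1=0$. The pole at $\Phi_3$ then gives $c_3=0$.
\item For $F_4$, the pole at $\Phi_8$ gives $c_4=0$. The highest poles at $\Phi_2$ and $\Phi_4$ give $9c_1+c_{2'}=0$ and $c_1+c_{2'}=0$, so $c_1=c_{2'}=0$. The pole at $\Phi_3$ then gives $c_3=0$.
\item For $E_8$, the pole at $\Phi_8$ gives $c_4=0$. The highest poles at $\Phi_2$ and $\Phi_4$ give $25c_1+c_{2'}=0$ and $9c_1+c_{2'}=0$, so $c_1=c_{2'}=0$. The pole at $\Phi_5$ gives $c_5=0$. The poles of order $4$ and $2$ at $\Phi_3$ give $c_3=0$ and then $c_6=0$.
\end{itemize}

Hence $g=0$. By \cite{Ca2}, the classes with $\det(1-w)=1$ are determined by their characteristic polynomials. These are $\Phi_6$ for $G_2$; $\Phi_{12}$ and $\Phi_6^2$ for $F_4$; and
\[
\Phi_{30},\ \Phi_{24},\ \Phi_{20},\ \Phi_{15},\ \Phi_{10}^2,\ \Phi_6\Phi_{18},\ \Phi_{12}^2,\ \Phi_6^2\Phi_{12},\ \Phi_6^4
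\]
for $E_8$. In each type their reciprocals are linearly independent. So $f=0$. \qed

\subsection{Proof of Theorem \ref{thm:cusp}}
Work in the apartment over $\breve E$ of a maximally split maximal torus of $G^*$, with a hyperspecial vertex as origin. Represent $s$ by an element of the dual torus, and let $R$ be the corresponding root system $R_\theta$. The twisted Frobenius elements for which $s$ defines a character of the twisted torus form a coset $W_R\vartheta$, where $\vartheta$ preserves a base of $R$. We may assume that $\vartheta$ fixes no nonzero vector of $V_0$, since otherwise there are no elliptic pairs of class $s$.

An element $\tilde w\in Q^\vee\rtimes W_R\vartheta$ with elliptic linear part $w$ defines an elliptic pair $(T_{\tilde w},\theta)$ in $G^*$. Its stable class depends only on $w$, and every stable class of elliptic pairs of class $s$ arises in this way; see \cite{DB} and \cite[\S4]{DR}. By hypothesis, the pairing of $\Theta$ with the corresponding $\Psi$ is a function $f(w)$. Extend $f$ by zero to non-elliptic elements.

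Let $y$ be the fixed point of $\tilde w$. It corresponds to the vertex of $T_{\tilde w}$, and the pairs $(T_{v\tilde w},\theta)$ with $v\in W_y$ all come from the reductive quotient at that vertex. Since $\Theta$ is a combination of supercuspidal characters, its $G_y^{*,+}$-invariants are a combination $\rho$ of cuspidal characters. Up to a sign independent of $v$, we have $f(vw)=\langle\rho,R_{v\tilde w}\theta\rangle$. This also holds for non-elliptic $vw$, where both sides vanish.

Jordan decomposition preserves multiplicities in Deligne--Lusztig characters \cite[Proposition 5.1]{Lu2}, and it sends cuspidal characters to cuspidal ones \cite[Theorem 3.2.22]{GM}. So $f$ is cuspidal on $W_yw$, and Proposition \ref{prop:weyl} applies. \qed

\section{Computation of the parameters}\label{s:main}

\subsection{The inductive statements}
We prove the following two statements for all inner twists $G$ of $G^*$, by induction on $\dim G^*$.
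\begin{itemize}
\item[(A$_G$)] If $\pi$ is a depth-zero supercuspidal representation of $G(E)$, then Theorem \ref{thm:main}(1) holds for $\pi$, the parameter $\overline\varphi_\pi$ is of discrete type, and $\gamma(\overline\varphi_\pi,x)\sim d_\pi$.
\item[(B$_G$)] If $\sigma$ is a depth-zero supercuspidal representation of a maximal Levi subgroup of $G$, then $\mu(\sigma\chi)\sim\mu(\varphi_\sigma\chi)$.
\end{itemize}
The next lemma shows that together they imply Theorem \ref{thm:main}.

\begin{lemma}\label{lem:block}
Let $\pi$, $(M,\sigma)$ and $\sigma_u$ be as in Subsection \ref{ss:jordan}, and assume \textup{(A$_M$)}.
\begin{enumerate}
\item There is an unramified character $\eta$ of $H_M(E)$ such that the image of $\varphi_\sigma$ in ${}^LH_M$ is $\lambda(\sigma_u\eta)$. Moreover $\mu_\alpha(\varphi_\sigma\chi)\sim\mu_\alpha(\sigma_u\eta\chi)$ for all $\alpha$.
\item If \textup{(B$_{M_\alpha}$)} also holds for all $\alpha$, then Theorem \ref{thm:main} holds for $\pi$.
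\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem:dJ}, applied to $M$, we have $d_\sigma\sim d_{\sigma_u}$. By (A$_M$) and Theorem \ref{thm:U}(3), the image of $\varphi_\sigma$ agrees with $\lambda(\sigma_u)$ modulo the center of $\widehat H_M$. This center is a torus, because $\widehat H$ is adjoint. So the discrepancy is an unramified twist $\eta$.

The inertial invariants of $\widehat{\mathfrak g}/\widehat{\mathfrak m}$ are $\widehat{\mathfrak h}/\widehat{\mathfrak h}_M$. The second assertion therefore follows from Theorem \ref{thm:U}(1).

(2) By (J3), (B$_{M_\alpha}$) and part (1),
\[
\mu_\alpha(\sigma_u\chi)\sim\mu_\alpha(\sigma\chi)\sim\mu_\alpha(\varphi_\sigma\chi)\sim\mu_\alpha(\sigma_u\eta\chi).
\]
Comparing the poles of largest modulus in \eqref{eq:mu0} gives $\eta(h_\alpha)=1$. So $\eta$ is trivial on $Q$, and $\sigma_u\eta\cong\sigma_u$. Finally, $\varphi$, $\lambda$ and $\LS$ are all compatible with parabolic induction.
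\end{proof}

\subsection{Stability of the Plancherel measure}
Let $M\subset G$ and $M^*\subset G^*$ be corresponding Levi subgroups. In this subsection and the next, $\cE$, $\Av$ and $\Psi$ refer to $M^*$ and its inner twists. For $\Theta\in\cE$ supported on $M$, put
\[
\nu_\chi(\Theta)=\sum_\sigma\deg(\sigma)\,\mu(\sigma\chi)\,\langle\Theta,[\sigma]\rangle,
\]
where $\sigma$ runs over the discrete series of $M(E)/\Lambda_M$. Define $\nu_\chi^*$ in the same way for $M^*$.

\begin{lemma}\label{lem:planch}
There is a constant $c\neq0$, equal to $1$ if $G=G^*$, with the following property. If $\Theta$ is supported on $M$, $\Theta^*$ is supported on $M^*$, and $\Av\,\Theta=\Av\,\Theta^*$, then $\nu_\chi(\Theta)=c\,\nu^*_\chi(\Theta^*)$ for all $\chi$.
\end{lemma}

\begin{proof}
Let $h$ and $h^*$ be cuspidal test functions on $M(E)$ and $M^*(E)$ with matching stable orbital integrals. The trace Paley--Wiener theorem gives $f\in C_c^\infty(G(E))$ with two properties. Its trace vanishes on everything induced from an elliptic tempered virtual character of a Levi subgroup not conjugate to $M$. On the one induced from an elliptic $\sigma$ on $M$, its trace is $\sum_w\tr(w\sigma)(h)$, where $w$ runs over $N_G(M)(E)/M(E)$. Choose $f^*$ likewise.

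The stable tempered characters of $G^*(E)$ are spanned by those induced from stable elliptic characters of Levi subgroups, and transfer commutes with induction. Two functions match precisely when they take equal values on these characters and their transfers; see \cite[\S6]{Ar} and \cite[Chapter XI]{MW}. Hence $f$ and $f^*$ match. By \cite[Proposition 2]{Ko}, $f(1)$ is a fixed nonzero multiple of $f^*(1)$.

By the Plancherel formula \cite{Wa}, $f(1)$ is a fixed positive multiple of
\[
\int\deg(\sigma)\,\mu(\sigma)\,\tr\sigma(h)\,d\sigma,
\]
taken over the discrete series of $M(E)$. The same holds for $f^*$.

Matching is preserved by translation under $\Lambda_M$ and by multiplication by unramified characters. Fourier inversion on $\Lambda_M$ therefore gives, for each unitary $\chi$, the proportionality of the two sums $\sum_\sigma\deg(\sigma)\mu(\sigma\chi)\tr\sigma(h)$ over $\sigma$ trivial on $\Lambda_M$. Now choose $h$ and $h^*$ whose elliptic orbital integrals, summed over $\Lambda_M$, are $\overline\Theta$ and $\overline{\Theta^*}$. The identity extends to all $\chi$ by rationality.
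\end{proof}

\subsection{Proof of (B$_G$)}
Let $M$ be a maximal Levi subgroup. We may assume that $\sigma$ is trivial on $\Lambda_M$. Put $\varphi=\varphi_\sigma$, and let $s$ be the class of $\sigma$ in $\widehat M$.

Choose a rational character $\xi$ of $M$ that is nontrivial on $A_M\cap G_{\mathrm{der}}$. Put $\chi_t=t^{\mathrm{val}\circ\xi}$ and $g(t)=\mu(\varphi\chi_t)$. If all roots of $R_\theta$ lie in $M$, then $g(t)$ and $\mu(\sigma\chi_t)$ are both constant. So assume otherwise.

By Lemma \ref{lem:block}(1), $g$ is proportional to the function \eqref{eq:mu0}, with $X$ a constant multiple of $t^n$ for some $n\geq1$. Its poles of largest modulus form a coset $\Pi$ of the group of $n$-th roots of unity. The form $g\,dt/t$ has the same nonzero residue at each point of $\Pi$.

Let $\sigma'$ be any supercuspidal representation of $M(E)/\Lambda_M$ with parameter $\varphi$ and class $s$. The same lemma and (J3) give
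\begin{equation}\label{eq:translate}
\mu(\sigma'\chi_t)=c_{\sigma'}\,g(t_{\sigma'}t)
\end{equation}
for some $t_{\sigma'}\in\C^\times$. Evaluating at $t=0$, where $g$ is a power of $q$, shows that $c_{\sigma'}>0$. We must show that $t_\sigma^n=1$.

\smallskip
\emph{Suppose that $s$ is regular for $M$.} At a pole of $\mu(\sigma\chi_t)$, the induced representation has an essentially square-integrable subquotient. By Theorem \ref{thm:regular}, $\varphi\chi_t$ is then of discrete type for $G$. This means that its Frobenius has the eigenvalues $1$ and $q$ with equal multiplicity on $\widehat{\mathfrak h}$.

On the Cartan subalgebra $\widehat{\mathfrak h}_M$, the eigenvalue $1$ occurs once and $q$ does not occur. So $t$ is a pole of $g$. Thus the poles of $g(t_\sigma t)$ are among the poles of $g(t)$. The two sets have the same size, so they coincide. Hence $t_\sigma\Pi=\Pi$ and $t_\sigma^n=1$.

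\smallskip
\emph{Suppose that $s$ is singular for $M$.} Let $\sigma'$ be a depth-zero discrete series representation of $M(E)$ or $M^*(E)$ that has parameter $\varphi$ and is not supercuspidal. Then $\mu(\sigma'\chi_t)$ is a product of corank one factors of its supercuspidal support \cite[\S\S IV.3, V.2]{Wa}. These factors belong to proper Levi subgroups of $G$ or $G^*$. By induction, $\mu(\sigma'\chi_t)\sim g(t)$.

Let $l$ be a linear form on $\C(t)$ with $l(g)=0$. Put
\[
\Theta_l=\sum_{\sigma'}\deg(\sigma')\;l\big(\mu(\sigma'\chi_t)\big)\,[\sigma'],
\]
where $\sigma'$ runs over the discrete series of $M(E)/\Lambda_M$ with parameter $\varphi$ and class $s$. Define $\Theta_l^*$ in the same way for $M^*$. By the previous paragraph, only supercuspidal representations contribute to either sum.

Let $(T,\theta)$ be an elliptic pair of class $s$, and let $j$ and $j^*$ embed $T$ into $M$ and $M^*$. By Theorems \ref{thm:hansen} and \ref{thm:stable}, the functions $e_\varphi\Psi_{j,\theta}$ and $e_\varphi\Psi_{j^*,\theta}$ have the same average. Apply Lemma \ref{lem:planch} to them, and then apply $l$. By \eqref{eq:pairing}, we get
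\[
\langle\Theta_l,\Psi_{j,\theta}\rangle=c\,\langle\Theta_l^*,\Psi_{j^*,\theta}\rangle .
\]
The same argument for $G=G^*$ shows that the right side does not depend on $j^*$. By Theorem \ref{thm:cusp}, it vanishes.

Now sum over the elliptic pairs of $M$ with the weights of \eqref{eq:d} at $x_i=q$. This gives
\[
\sum_{\sigma'}\deg(\sigma')\,d_{\sigma'}(q,\dots,q)\;l\big(\mu(\sigma'\chi_t)\big)=0,
\]
where $\sigma'$ runs over the supercuspidal representations in \eqref{eq:translate}. This holds for every $l$ with $l(g)=0$. By Lemma \ref{lem:EP} and \eqref{eq:translate}, there are numbers $p_{\sigma'}>0$ such that
\[
\sum_{\sigma'}p_{\sigma'}\,g(t_{\sigma'}t)\in\C\,g(t).
\]

Each $\sigma'$ is unitary, so each summand has its zeros on the unit circle. Hence all the $|t_{\sigma'}|$ are equal. The residues at the poles of largest modulus are positive multiples of a single number, so they cannot cancel. It follows that $\bigcup_{\sigma'}t_{\sigma'}^{-1}\Pi=\Pi$. In particular $t_\sigma^n=1$. This proves (B$_G$).

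\subsection{Proof of (A$_G$)}
We return to the space $\cE$ for $G^*$. By Lemma \ref{lem:block}, Theorem \ref{thm:main} is now known for all non-supercuspidal representations of all inner twists.

Let $\pi$ be supercuspidal and trivial on $\Lambda_G$. Put $s=\LS(\pi)$ and $\varphi=\varphi_\pi$. If $s$ is regular, then $H$ is trivial and (A$_G$) follows from Theorem \ref{thm:regular}(1). So let $s$ be singular.

Let $\Xi(x)$ be the sum of the terms $\Psi/(|W(T,\theta)|\,\Delta_{T,\theta}(x))$ over all inner twists and all conjugacy classes of elliptic pairs of class $s$. The conjugacy classes in a given stable class are the orbits on $\cX_T$ of the stabilizer $W^{\mathrm{st}}(T,\theta)$ of $\theta$ in $(N_G(T)/T)(E)$. The stabilizer of $j$ is $W(jT,\theta)$. Hence
\begin{equation}\label{eq:Xi}
\Xi(x)=\sum_{\text{stable classes}}\frac1{|W^{\mathrm{st}}(T,\theta)|\,\Delta_{T,\theta}(x)}\sum_{j\in\cX_T}\Psi_{j,\theta},
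\end{equation}
and Theorem \ref{thm:stable} gives $\Av\,\Xi=\Xi$. By \eqref{eq:pairing}, $\langle\Xi,[\pi']\rangle$ equals $d_{\pi'}$ if $\pi'$ has depth zero and class $s$. It is zero for all other irreducible $\pi'$.

Define a space $L$ of rational functions as follows. If $\varphi$ is tame, $\varphi(\tau_E)$ is conjugate to $s$, and $\overline\varphi$ is of discrete type, let $L=\C\,\gamma(\overline\varphi,x)$. Otherwise let $L=0$.

Let $\pi'$ be non-supercuspidal of class $s$ with $\varphi_{\pi'}=\varphi$. By Theorem \ref{thm:main} for $\pi'$, every constituent of $J(\pi')$ has Lusztig parameter $\overline\varphi$. Lemma \ref{lem:dJ} and Theorem \ref{thm:U}(2) then give $d_{\pi'}\in L$.

Let $l$ be a linear form on rational functions that vanishes on $L$, and put $\Theta=e_\varphi\,l(\Xi)$. By the previous paragraph, $\Theta$ is orthogonal to all non-supercuspidal characters. So it is a combination of supercuspidal characters.

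By Theorem \ref{thm:hansen}, we have $\Av\,\Theta=\Theta$. By Theorem \ref{thm:stable}, the number $\langle\Theta,\Psi_{j,\theta}\rangle$ is therefore independent of $j\in\cX_T$. Theorem \ref{thm:cusp}, applied to the component of $\Theta$ on $G^*$, shows that this number is zero for all pairs of class $s$. Hence
\[
\langle\Theta,\Theta\rangle=\langle\Theta,l(\Xi)\rangle=0,\qquad\text{and so}\qquad l(d_\pi)=\langle\Theta,[\pi]\rangle=0 .
\]
As $l$ was arbitrary, $d_\pi\in L$. But $d_\pi\neq0$ by Lemma \ref{lem:dJ}. So $L\neq0$ and $d_\pi\sim\gamma(\overline\varphi,x)$, which is (A$_G$).

This completes the induction and the proof of Theorem \ref{thm:main}. \qed

\section{Compatibility with Lusztig's classification and other consequences}\label{s:cons}

\subsection{Unipotent representations}
\begin{proof}[Proof of Theorem \ref{thm:unip}]
Let $G$ have arbitrary center, and choose $\widetilde G$ as in Subsection \ref{ss:notation}. We may take $\widetilde\pi$ to be unipotent. Then $s=1$, so $\varphi_\pi$ is unramified.

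The group $H$ is the simply connected cover of $G_{\mathrm{der}}$. The representation $J(\widetilde\pi)$ is the part of the pullback of $\widetilde\pi$ to $H(E)$ that lies in the block of $\kappa$. So we may take $\pi_u$ to be a constituent of the pullback of $\pi$.

By Theorem \ref{thm:main}(2), $\varphi_\pi$ and $\lambda(\pi)$ have the same image in ${}^LH$. After conjugation, their Frobenius elements differ by an element of $Z(\widehat G)$. This is a weakly unramified twist, and $Z(\widehat G)$ is trivial when $G$ is semisimple and simply connected.
\end{proof}

\subsection{Discrete series}
\begin{proof}[Proof of Theorem \ref{thm:ds}]
(1) By Lemma \ref{lem:EP}, $d_\pi\neq0$. So there is an elliptic pair of class $s$, and Frobenius fixes no nonzero vector of $V_0$. By Lemma \ref{lem:dJ}, Theorem \ref{thm:U}(2) and Theorem \ref{thm:main}, the parameter $\overline\varphi_\pi$ is of discrete type.

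The associated homomorphism from $\mathrm{SL}_2$ to $\widehat H$ lifts to $Z_{\widehat G}(s)$. It defines an $L$-parameter with semisimplification $\varphi_\pi$. This parameter is discrete, since Frobenius has no invariants in $V_0$.

(2) Both sides are products of corank one factors attached to the supercuspidal support of $\sigma$. Apply (B) to each factor.
\end{proof}

\subsection{Characterization by stability}
\begin{proof}[Proof of Theorem \ref{thm:unique}]
The Fargues--Scholze correspondence has the three properties, by \cite[Theorem I.9.6]{FS} and Theorems \ref{thm:regular} and \ref{thm:hansen}. By induction on the dimension, any two families with these properties agree on non-supercuspidal representations and on regular supercuspidal ones.

So let $\pi$ be supercuspidal, trivial on $\Lambda_G$, and of singular class $s$. It suffices to find a non-supercuspidal $\pi'$ of class $s$ with $\langle\Av[\pi],[\pi']\rangle\neq0$.

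Suppose that there is none. Let $\Theta$ be the orthogonal projection of $\Av[\pi]$ to the span of the depth-zero characters of class $s$. Then $\Theta$ is a combination of supercuspidal characters. For pairs of class $s$, we have
\[
\langle\Theta,\Psi_{j,\theta}\rangle=\langle[\pi],\Av\,\Psi_{j,\theta}\rangle,
\]
which is independent of $j$ by Theorem \ref{thm:stable}. By Theorem \ref{thm:cusp}, these numbers vanish. Then \eqref{eq:Xi} gives $d_\pi=\langle\Xi,\Av[\pi]\rangle=0$, contrary to Lemma \ref{lem:dJ}.
\end{proof}

\subsection{Modular coefficients}
\begin{corollary}\label{cor:modl}
Let $\ell\neq p$, and let $\pi$ be an irreducible depth-zero representation of $G(E)$ over $\overline{\mathbb F}_\ell$. Then $\varphi_\pi$ is tame, and $\varphi_\pi(\tau_E)$ has image $\LS(\pi)$ in $\widehat T/\!/W$.
\end{corollary}

\begin{proof}
For some $y$, the representation $\pi$ is a quotient of the torsion-free module
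\[
\mathcal P=\operatorname{c-Ind}_{G_y}^{G(E)}\big(e\,\overline\Z_\ell[\sG_y(k)]\big).
\]
Here $e$ is the sum of the idempotents of those Lusztig series whose class reduces to $\LS(\pi)$; it is $\ell$-integral \cite{La}.

Let $z$ be an integral excursion operator attached to a tuple of elements of $I_E$. By Theorem \ref{thm:main}(1), $z$ takes finitely many values $a_1,\dots,a_m$ on the Bernstein components that occur in $\mathcal P[1/\ell]$. All of these reduce to the value $a$ of $z$ on the tame inertial parameter given by $\LS(\pi)$.

The Bernstein center is reduced, so $\prod_i(z-a_i)$ kills $\mathcal P$. Therefore $z$ acts on $\pi$ by $a$. These operators determine $\varphi_\pi|_{I_E}$ up to conjugacy.
\end{proof}

\end{document}
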